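# Uniqueness for p-Laplace type equations with arbitrary measure data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that renormalized solutions of $u_t-\operatorname{div}a(x,t,Du)=\mu$ are unique for every finite signed measure $\mu$ when $\frac{2n}{n+1}<p\le2$. We also prove that renormalized solutions of $-\Delta_pu=\mu$ are unique for every finite signed measure and every $1<p<\infty$. The domain is any bounded open set, and the coefficients need only be measurable. In both cases the solution depends monotonically and continuously on $\mu$.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded and open, and let $\Omega_T=\Omega\times(0,T)$. For a finite signed measure $\mu$, with total variation $\|\mu\|$, we consider

$$u_t-\operatorname{div}a(x,t,Du)=\mu\ \text{ in }\Omega_T,\qquad u=0\ \text{ on the parabolic boundary},\tag{P}$$

$$-\operatorname{div}a(x,Du)=\mu\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega.\tag{E}$$

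We suppress $(x,t)$ in the Carathéodory field $a$. We assume $a(0)=0$ and

$$\begin{aligned}(a(\xi)-a(\eta))\cdot(\xi-\eta)&\ge\Lambda^{-1}(|\xi|+|\eta|)^{p-2}|\xi-\eta|^2,\\ |a(\xi)-a(\eta)|&\le\Lambda(|\xi|+|\eta|)^{p-2}|\xi-\eta|.\end{aligned}\tag{1}$$

This covers the $p$-Laplacian and the operators of Park and Shin [22].

### Previous results

Distributional solutions need not be unique, even for linear equations [27]. One therefore works with solutions obtained as limits of approximations (SOLA) [4], or with renormalized solutions. The latter were constructed for general measures by Dal Maso, Murat, Orsina and Prignet [7] for (E), and by Petitta [23] and Petitta–Porretta [25] for (P).

For (E) with $p\le n$, uniqueness was known in the following cases:

- $\mu\in L^1$ [1], or more generally $\mu$ vanishing on sets of zero capacity [5];
- $p=n$ [14, 12], and $p=2$ by Stampacchia's duality method;
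- a Dirac mass, for the $p$-Laplacian [17];
- pairs of solutions assumed a priori to be comparable [7, 15].

The general problem is stated as open in Kilpeläinen's ICM lecture [18]. See [26] for a recent account.

For (P), uniqueness was known for $L^1$ data [2], for measures vanishing on sets of zero parabolic capacity [13, 24], and for linear equations [23]. Park and Shin [22] prove gradient estimates for renormalized solutions in the singular range, and call their uniqueness "a major open problem".

### New results

For (P) put $X=\Omega_T$ and $V=L^p(0,T;W^{1,p}_0(\Omega))$. For (E) put $X=\Omega$ and $V=W_0^{1,p}(\Omega)$.

*Narrow convergence* of measures means convergence against bounded continuous functions on $X$. By Prokhorov's theorem [6, §8.6], it is equivalent to distributional convergence together with $\sup_j\|\mu_j\|<\infty$ and

$$\inf_{\zeta\in C_c^\infty(X),\ 0\le\zeta\le1}\ \limsup_j\int(1-\zeta)\,d|\mu_j|=0.\tag{2}$$

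An *energy solution* with measure datum $\gamma$ is a function in $V\cap L^\infty$ that satisfies the equation against all test functions in $C_c^\infty(\Omega\times[0,T))$, respectively $C_c^\infty(\Omega)$.

**Definition.** An *approximable solution* with datum $\mu$ is an a.e. limit of energy solutions whose data converge narrowly to $\mu$.

Let $T_k$ denote truncation at heights $\pm k$. As usual, $Du$ is defined by $DT_k(u)=\mathbb 1_{\{|u|<k\}}Du$.

Suppose $u$ is a renormalized solution in the sense of [7] for (E), or of [25, 22] for (P). Then $T_k(u)$ is an energy solution, and its datum converges narrowly to $\mu$ as $k\to\infty$. This is part of the definition in [25, 22], and of one of the equivalent definitions in [7]. Thus **every renormalized solution is approximable**. So is every SOLA built from bounded data $f_j\rightharpoonup\mu$ with $\limsup\|f_j\|_1\le\|\mu\|$.

**Theorem A.** *Assume (1) and $\frac{2n}{n+1}<p\le2$. For every finite signed measure $\mu$, problem (P) has exactly one approximable solution $u_\mu$. In particular, the renormalized solution is unique.*

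*If $\mu_j\to\mu$ narrowly, then $u_{\mu_j}\to u_\mu$ and $Du_{\mu_j}\to Du_\mu$ in measure. Moreover, $u=u_\mu$ and $v=u_{\tilde\mu}$ satisfy*

$$\int_{\{|u-v|<s\}}(a(Du)-a(Dv))\cdot(Du-Dv)\le s\|\mu-\tilde\mu\|\qquad(s>0),\tag{3}$$

$$\|(u-v)^+\|_{L^\infty(0,T;L^1)}\le\|(\mu-\tilde\mu)^+\|.\tag{4}$$

**Theorem B.** *Assume (1) and one of the following:*

*(i) $1<p<\infty$ and $a(x,\lambda\xi)=|\lambda|^{p-2}\lambda\,a(x,\xi)$ for all real $\lambda\neq0$;*

*(ii) $\frac{2n}{n+1}<p\le2$.*

*For every finite signed measure $\mu$, problem (E) has exactly one approximable solution $u_\mu$. In particular, the renormalized solution is unique. The continuity statement of Theorem A and (3) hold, and $\mu\le\tilde\mu$ implies $u_\mu\le u_{\tilde\mu}$.*

Theorem A covers the whole singular range in which the fundamental solution exists, including the range of [22]. It includes measure initial data, since $\mu$ may charge a time slice. We do not treat (P) for $p>2$, or fields that are merely strictly monotone.

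### Method

We dominate the two solutions by a supersolution. Where that supersolution is large, a bounded function recording the sign of $u-v$ has much less energy than scaling predicts. The distributional equation for $u-v$ then shows that no flux escapes through the singular set.

For (E), the energy gain comes from a test of Picone or Díaz–Saá type [8]. For (P), it comes from logarithmic estimates in the manner of Moser. We also borrow from Lipschitz truncation [20, 19], intrinsic scaling [9], and renormalization by mollification [11].

We write $\langle f\rangle_B$ for the average over $B$, and $p'=p/(p-1)$. Constants may depend on $n,p,\Lambda$ and on the bound for the masses of the data.

## 2. Reduction to smooth data

We use the following standard facts [1, 3, 24]. Bounded data give unique energy solutions, and these satisfy the comparison principle, (3) and, for (P), (4).

Suppose bounded data $f_j$ are bounded in $L^1$. Then the solutions satisfy $\int|DT_s(u_j)|^p\le Cs$, and for (P) they are bounded in $L^\infty(0,T;L^1)$. Along a subsequence,

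$$u_j\to u\ \text{ and }\ Du_j\to Du\ \text{ a.e.},\qquad a(Du_j)\to a(Du)\ \text{ in }L^1,\tag{5}$$

where $T_s(u)\in V$ for all $s$. If $p>\frac{2n}{n+1}$, then also $u_j\to u$ in $L^1$.

**Lemma 1.** *Every approximable solution is an a.e. limit of energy solutions with data $f_j\in C_c^\infty(X)$ converging narrowly to $\mu$.*

*Proof.* Let $U$ be an energy solution of (P) with datum $\gamma$, both extended by zero to $t<0$. Let a superscript $\varepsilon$ denote mollification in time with a kernel supported in $(0,\varepsilon)$. Then
$$\gamma^\varepsilon=\partial_tU^\varepsilon-\operatorname{div}(a(DU))^\varepsilon$$
belongs to $V'$ and is a measure of mass at most $\|\gamma\|$. By density, $\gamma^\varepsilon(\varphi)\le\|\gamma\|\|\varphi\|_\infty$ for bounded $\varphi\in V$.

Since $V$ is reflexive, the Hahn–Banach theorem puts $\gamma^\varepsilon$ in the $V'$-closure of $\{f\in C_c^\infty(X):\|f\|_1\le\|\gamma\|\}$. Choose $f_\varepsilon$ in this set with $\|f_\varepsilon-\gamma^\varepsilon\|_{V'}\le\varepsilon$, and let $U_\varepsilon$ be its solution. Then
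$$\partial_t(U_\varepsilon-U^\varepsilon)-\operatorname{div}\big(a(DU_\varepsilon)-a(DU^\varepsilon)\big)\to0\quad\text{in }V'.$$
Testing with $U_\varepsilon-U^\varepsilon$ and using (1) gives $U_\varepsilon\to U$ in $V$.

Also $f_\varepsilon\to\gamma$ in distributions and $\|f_\varepsilon\|_1\le\|\gamma\|$. Hence $\limsup\int(1-\zeta)|f_\varepsilon|\le\int(1-\zeta)\,d|\gamma|$ for every $\zeta$ as in (2). A diagonal argument finishes the proof. For (E), omit the time mollification. ∎

**Proposition 2.** *Under the hypotheses of Theorem A or B, let $f_j,\tilde f_j\in C_c^\infty(X)$ converge narrowly to the same measure $\mu$. If the corresponding solutions $u_j,v_j$ converge to $u,v$ as in (5), then $u=v$.*

This implies both theorems. Uniqueness follows from Lemma 1. Existence, comparison, (3) and (4) follow by cutting off and mollifying the measures, and using (5) and Fatou's lemma. Continuity follows from uniqueness, (5) and a diagonal argument.

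The rest of the paper proves Proposition 2. Throughout,
$$w=u-v,\qquad Dw=Du-Dv,\qquad F=a(Du)-a(Dv),\qquad \varrho_j=|f_j|+|\tilde f_j|.$$

## 3. The elliptic problem with a homogeneous field

Assume (i) of Theorem B. Let $z_j-1$ solve (E) with datum $\varrho_j$. By comparison, $|u_j|,|v_j|\le z_j-1$. Pass to a subsequence with $z_j\to z$ as in (5), and put $G=|Du|+|Dv|+|Dz|$. Then $\operatorname{div}F=0$ and

$$\int_{\{z\le k\}}G^p\le Ck,\qquad\int_{\{z\ge k\}}G^pz^{-b}\le C_bk^{1-b}\quad(b>1).\tag{6}$$

The second bound follows from the first by dyadic summation. Both hold uniformly for the approximations, so $\varphi:=w/z\in W_0^{1,p}(\Omega)\cap L^\infty$.

**Step 1: the quotient has small energy.** We claim that

$$\int_{\{z\ge k\}}|D\varphi|^p=o(k^{1-p})\qquad(k\to\infty).\tag{7}$$

Put $\rho_j=u_j/z_j$. Test the equation for $u_j$ with $\rho_j$, test the equation for $z_j$ with $|\rho_j|^p/p$, and subtract. Homogeneity gives
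$$\int\frac1{z_j}\big(a(Du_j)-a(\rho_jDz_j)\big)\cdot(Du_j-\rho_jDz_j)\le\|f_j\|_1.$$
Let $\rho=u/z$. If $p\ge2$, then (1) and Fatou's lemma give $z^{p-1}|D\rho|^p\in L^1$, which yields (7) for $\rho$. If $p<2$, they give $zG^{p-2}|D\rho|^2\in L^1$. Then, by Hölder's inequality and (6),
$$\int_{\{z\ge k\}}|D\rho|^p\le\Big(\int_{\{z\ge k\}}zG^{p-2}|D\rho|^2\Big)^{\frac p2}\Big(\int_{\{z\ge k\}}G^pz^{-\frac p{2-p}}\Big)^{1-\frac p2}=o(k^{1-p}).$$
The same holds for $v/z$, and (7) follows.

**Step 2: admissible test functions.** The weak Harnack inequality for nonnegative supersolutions [16, Ch. 3] applies to $z_j$ and passes to the limit. It gives an exponent $s>p-1$ such that

$$\langle z^s\rangle_B\le C\operatorname*{ess\,inf}_Bz^s\qquad\text{whenever }4B\subset\Omega.\tag{8}$$

We deduce that

$$\int F\cdot D\eta=0\quad\text{for compactly supported }\eta\in W^{1,p}(\Omega)\text{ with }\int|D\eta|^pz^s<\infty.\tag{9}$$

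Indeed, by (8) the mollifications of $\eta$ satisfy
$$\int|D\eta^\varepsilon|^pz^s\le\int|D\eta|^p(z^s)^\varepsilon\le C\int|D\eta|^pz^s.$$
So $D\eta^\varepsilon\rightharpoonup D\eta$ in $L^p(z^sdx)$. By (6), $\int|F|^{p'}z^{-s/(p-1)}<\infty$, so we may pass to the limit in $\int F\cdot D\eta^\varepsilon=0$.

**Step 3: smoothing the quotient where $z$ is large.** Let $O$ be the largest open subset of $\Omega$ on which $z\ge k$ a.e. By (8), $\langle z^s\rangle_B\le Ck^s$ whenever $4B\subset\Omega$ and $B\not\subset O$. In particular $z\le Ck$ a.e. outside $O$. Put
$$r(x)=\tfrac14\operatorname{dist}(x,\mathbb R^n\setminus O),\qquad\varphi_k(x)=\frac1{|B_1|}\int_{B_1}\varphi(x+r(x)y)\,dy.$$
The maps $x\mapsto x+r(x)y$ are uniformly bi-Lipschitz. Hence $\varphi_k\in W^{1,p}$, $\varphi_k=\varphi$ outside $O$, and
$$|D\varphi_k(x)|^p\le C\langle|D\varphi|^p\rangle_{B_{r(x)}(x)}\qquad\text{for a.e. }x\in O.$$

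Fix $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$. Since $|O|\to0$, we have $\sup r\to0$ as $k\to\infty$. If $x'\in B_{r(x)}(x)$, then $r(x')$ is comparable to $r(x)$, and $x\in B_{5r(x')}(x')\not\subset O$. For large $k$, Fubini's theorem and (7) therefore give

$$\int_O\zeta|D\varphi_k|^p(z/k)^s\le C\int_O|D\varphi|^p=o(k^{1-p}).\tag{10}$$

Let $h_k=\min\{1,(2z/k-1)^+\}$ and $A_k=\{k/2<z<k\}$. By (9) with $\eta=\zeta h_k\varphi_k$,
$$\frac2k\int_{A_k}\zeta\varphi F\cdot Dz=-\int h_k\varphi_kF\cdot D\zeta-\int_{\Omega\setminus O}\zeta h_kF\cdot D\varphi-\int_O\zeta F\cdot D\varphi_k.$$
The first term on the right tends to zero because $F\in L^1$. By (6),
$$\int_{\{z\ge k/2\}}|F|^{p'}(z/k)^{-s/(p-1)}\le Ck.$$
So the other two terms are $k^{1/p'}o(k^{-1/p'})$, by Hölder's inequality, (7) and (10).

On the left, $\varphi Dz=Dw-zD\varphi$, and $\int_{A_k}|F||D\varphi|\to0$ in the same way. Thus
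$$\frac1k\int_{A_k}\zeta F\cdot Dw\to0.$$
By (1), $|F|\le C(F\cdot Dw)^{1/p'}$ if $p\le2$, and $|F|\le C(F\cdot Dw)^{1/2}G^{(p-2)/2}$ if $p\ge2$. With (6) we obtain

$$\frac1k\int_{A_k}\zeta|F||Dz|\to0.\tag{11}$$

**Step 4: conclusion.** Use $\eta=\zeta(1-h_k)\tanh w$ in (9) and let $k\to\infty$. By (11),
$$\int\zeta\tanh'(w)F\cdot Dw+\int\tanh(w)F\cdot D\zeta=0.$$
Next test the equation for $u_j-v_j$ with $(1-\zeta)\tanh(u_j-v_j)$. Pass to the limit by Fatou's lemma and add the last identity:
$$\int\tanh'(w)F\cdot Dw\le\limsup_j\int(1-\zeta)\varrho_j.$$
By (2), $Dw=0$ a.e.

Finally, the functions $\tanh(w)\,(1-(|u|+|v|)/k)^+$ lie in $W_0^{1,p}(\Omega)$, and now have $p$-energy $O(k^{1-p})$. Poincaré's inequality gives $w=0$. ∎

## 4. The parabolic problem

For $p=2$ the classical duality argument applies. By (1), $a(Du_j)-a(Dv_j)=A_jD(u_j-v_j)$ with $A_j$ uniformly bounded and elliptic; one may take a multiple of the identity plus a skew matrix. For $\phi\in C_c^\infty(\Omega_T)$, the solutions $\Phi_j$ of the backward adjoint problems with source $\phi$ are uniformly bounded and locally equicontinuous [21]. Hence, by (2),
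$$\int(u_j-v_j)\phi=\int(f_j-\tilde f_j)\Phi_j\to0.$$

From now on $\frac{2n}{n+1}<p<2$.

### 4.1 Notation

Put $\kappa=p(n+1)-2n>0$ and $p^*=np/(n-p)$. Fix
$$0<\alpha<\min\Big\{\frac\kappa n,\frac{2-p}{p-1}\Big\},\qquad\beta=\frac{p-1-\alpha}p,\qquad q=\frac{p^*}p>1.$$
Then $\beta p^*>1$, $(1+\alpha)(p-1)<1$ and $\alpha<\kappa/p$.

Let $z_{1,j}$ and $-z_{2,j}$ solve (P) with data $\varrho_j$ and $-\varrho_j$. Each $z_{i,j}$ is a nonnegative supersolution for a field satisfying (1), and $-z_{2,j}\le u_j,v_j\le z_{1,j}$. Along a subsequence, $z_{i,j}\to z_i$ as in (5) and $\varrho_j\rightharpoonup\varrho$. Set
$$Z=z_1+z_2\ge|u|,|v|,\qquad G_0=|Du|+|Dv|,\qquad G=G_0+|Dz_1|+|Dz_2|.$$

We write $(y,Y)$ for any of the three pairs $(w,F)$, $(u,a(Du))$, $(v,a(Dv))$. Thus $y_t-\operatorname{div}Y$ equals $0$ for the first pair and $\mu$ for the others. By (1) and Section 2,

$$\begin{gathered}|Y|^{p'}\le CY\cdot Dy,\qquad|Dy|\le C(Y\cdot Dy)^{1/2}G_0^{1-p/2},\\ \int_{\{|y|\le s\}}Y\cdot Dy+\int_{\{Z\le s\}}G^p\le Cs.\end{gathered}\tag{12}$$

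The levels $k,l,m$ below are large powers of $2$. Define
$$g_k=k^\alpha\sum_{U\in\{u,v,z_1,z_2\}}\frac{|DU|^p}{(k+|U|)^{1+\alpha}},\qquad\pi_k=\varrho+g_k\,dx\,dt,$$
both extended by zero outside $\Omega_T$. Dyadic summation gives $\|\pi_k\|\le C$.

A *$k$-cylinder* of radius $r$ is a set
$$Q=B\times I=B_r(x_0)\times(t_0-\tau,t_0+\tau),\qquad\tau=k^{2-p}r^p.$$
These are the balls of the metric $\max\{|x-x'|,(k^{p-2}|t-t'|)^{1/p}\}$, which is doubling uniformly in $k$. Dilates $\lambda Q$ refer to this metric.

### 4.2 Exceptional sets

We use De Giorgi's lemma [10, Ch. 3, Lemma 3.1] in the following form. There is $\sigma_0>0$ such that, if $z\ge0$ is a bounded weak supersolution in $2Q$ and $|\{z\le2k\}\cap2Q|\le\sigma_0|2Q|$, then $z\ge k$ a.e. in the $k$-cylinder $Q$.

**Lemma 3.** *There are $\sigma,C_0>0$ with the following property. Let $Q=B\times I$ be a $k$-cylinder with $4Q\Subset\Omega_T$ and $\pi_k(4Q)\le\sigma k(4r)^n$. Then either $Z\ge k$ a.e. in $Q$, or*

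$$\langle Z(\cdot,t)\rangle_B\le C_0k\quad\text{for a.e. }t\in I.\tag{13}$$

*Proof.* By scaling, take $k=r=1$. Let $z$ be $z_1$ or $z_2$. Choose a cutoff $\theta$ supported in $B_4$, equal to $1$ on $B_2$, with $|D\theta|\le C\theta^{1/p}$. On the time interval of $4Q$ put
$$N(t)=\int(1+z)\theta\,dx,\qquad N^*=\operatorname{ess\,sup}N,\qquad e(t)=\int_{B_4}g_1\,dx.$$
Since $(1+\alpha)(p-1)<1$, Hölder's inequality gives $\int|Dz|^{p-1}|D\theta|\,dx\le Ce^{1/p'}N^{1/p}$. For small $\sigma$, the equation then gives
$$\operatorname{ess\,osc}N\le C\sigma+C\sigma^{1/p'}(N^*)^{1/p}\le N^*/2.$$

The function $f=(1+z)^\beta$ satisfies $\|f-\langle f\rangle_{B_4}\|_{L^{p^*}(B_4)}\le Ce^{1/p}$. As $1/\beta<p^*$, it follows that
$$(N^*/2)^\beta\le C\langle f\rangle_{B_4}+Ce^{1/p}.$$
Suppose $N^*$ exceeds a large constant. Then $\langle f\rangle_{B_4}\ge3^\beta+1$ whenever $e(t)\le1$, and therefore $|\{z(\cdot,t)\le2\}\cap B_4|\le Ce(t)$. This bound is trivial when $e(t)>1$.

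Integrating in time gives $|\{z\le2\}\cap2Q|\le C\sigma<\sigma_0|2Q|$. De Giorgi's lemma applies to $z_{i,j}$ for large $j$, so $z\ge1$ in $Q$. If instead $N^*$ is below that constant for both $z_1$ and $z_2$, we have (13). ∎

**Lemma 4.** *Let $B=B_r(x)\subset\Omega$, and put $e_r(x,t)=r^pk^{1-p}\langle g_k(\cdot,t)\rangle_B$. For a.e. $t$ with $\langle Z(\cdot,t)\rangle_B\le C_1k$, and all $L\ge L_0(C_1)$,*

$$\langle Z\mathbb 1_{\{Z>Lk\}}\rangle_B\le C(C_1)\,k\min\{1,L^{1-\beta p^*}e_r^q\}.\tag{14}$$

*Moreover, for fixed $k$,*

$$\lim_{r\to0}r^{-p}\int_{\mathbb R^{n+1}}\min\{1,e_r^q\}\,dx\,dt=0.\tag{15}$$

*Proof.* The function $f=((1+Z/k)^\beta-(1+2C_1)^\beta)^+$ vanishes on half of $B$, and $r^p\langle|Df|^p\rangle_B\le Ce_r$. By Sobolev's inequality, $\langle f^{p^*}\rangle_B\le Ce_r^q$. On $\{Z>Lk\}$ we have $Z/k\le CL^{1-\beta p^*}f^{p^*}$. This proves (14).

In (15), the function $r^{-p}\min\{1,e_r^q\}$ tends to zero a.e. It is dominated by $r^{-p}e_r$, which converges in $L^1$. ∎

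Call a $k$-cylinder *heavy* if $\pi_k(Q)>\sigma kr^n$, and let $E_k$ be the union of the heavy $k$-cylinders. Let $O_k$ be the union of $E_k$ and the largest open subset of $\Omega_T$ on which $Z\ge k$ a.e. By Lemma 3,

$$\text{(13) holds for every $k$-cylinder with }4Q\Subset\Omega_T\text{ and }Q\not\subset O_k.\tag{16}$$

In particular $Z\le C_0k$ a.e. outside $O_k$.

We need cutoffs for these sets. Let $\mathcal W$ be the class of bounded functions $\psi$ on $\Omega_T$ with $D\psi\in L^p$ and a specified decomposition $\psi_t=\operatorname{div}\Sigma+\gamma$. Here the *flux* $\Sigma$ is in $L^{p'}$ and the *source* $\gamma$ is a finite measure. We use two rules.

**(R1)** Let $S\in C^2$ have compactly supported derivative, and let $U\in\{u,v,z_1,-z_2\}$. Then $S(U/k)\in\mathcal W$, with flux $k^{-1}S'(U/k)a(DU)$. The norms of its gradient, flux and source are $O(k^{-1/p'})$, $O(k^{-1/p})$ and $O(k^{-1})$. This follows by passing to the limit in the chain rule for the approximations.

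**(R2)** Let $\psi_1,\dots,\psi_d\in\mathcal W$ and $\Phi\in C^2$. Then $\Phi(\vec\psi)\in\mathcal W$, with flux $\sum_i\partial_i\Phi(\vec\psi)\Sigma_i$. Its source has mass at most
$$\sum_i\Big(\sup|\partial_i\Phi|\,\|\gamma_i\|+\|\Sigma_i\|_{p'}\|D(\partial_i\Phi(\vec\psi))\|_p\Big),$$
with the supremum over the convex hull of the range of $\vec\psi$. This follows by mollification.

**Lemma 5.** *The sets $O_k$ decrease with $k$, and $k|O_k|\to0$. The diameters of the $k$-cylinders contained in $O_k$ tend to zero uniformly.*

*There are $c>0$ and $\chi_k\in\mathcal W$, $0\le\chi_k\le1$, with $\chi_k=1$ a.e. in $O_k$ and $\chi_k=0$ a.e. outside $O_{ck}$. The flux $\Sigma_k$ vanishes a.e. outside $O_{ck}\setminus O_k$, and*

$$\|D\chi_k\|_p\le Ck^{-1/p'},\qquad|\Sigma_k|\le Ck^{-1}G^{p-1}\mathbb 1_{\{Z\le k\}},\qquad\|\gamma_k\|\le C/k.\tag{17}$$

*Proof.* A heavy cylinder has $r^n\le C/k$, and hence $\tau\le Ck^{-\kappa/n}$. Vitali's lemma gives disjoint heavy cylinders $Q_i$ with $E_k\subset\bigcup5Q_i$ and $\sum r_i^n\le C/k$. Since $Z\in L^1$, it follows that $k|O_k|\to0$.

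Since $Z\in L^\infty(0,T;L^1)$, almost every time slice of $O_k$ has measure at most $C/k$. So any $k$-cylinder in $O_k$ also has $r^n\le C/k$, and its diameter is small.

Let $Q$ be a heavy $k$-cylinder, $l\le k$ and $\lambda\ge1$. Then $\lambda Q$ lies in the concentric $l$-cylinder $Q'$ of radius $R=\lambda(k/l)^{(2-p)/p}r$. Since $\pi_l\ge(l/k)^\alpha\pi_k$,
$$\frac{\pi_l(Q')}{lR^n}>\lambda^{-n}(k/l)^{\kappa/p-\alpha}\sigma.$$
Taking $\lambda=1$ gives $O_k\subset O_l$. Taking $\lambda=6$ gives $6Q_i\subset E_{ck}$ for a small dyadic $c$, which we also take below $1/(2C_0)$.

Let $\xi$ be the supremum of standard cutoffs equal to $1$ on $5Q_i$ and supported in $6Q_i$. Then $\int|D\xi|^p\le Ck^{1-p}$ and $\int|\xi_t|\le C/k$.

Put $\chi_k=\chi(Z/k+\xi)$, where $\chi$ is smooth and increases from $0$ at $1/2$ to $1$ at $1$. Each $z_i/k$ may be replaced here by a smooth truncation equal to the identity on $[0,1]$. So (R1) and (R2) give the assertions. ∎

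### 4.3 A chain rule

A superscript $\varepsilon$ now denotes convolution with a standard product kernel supported in $B_\varepsilon\times(-\varepsilon^2,\varepsilon^2)$. Fix a sequence $\varepsilon\to0$ along which
$$M(k)=\lim_\varepsilon\int_{O_k}|\mu|^\varepsilon$$
exists for every level $k$. The numbers $M(k)$ decrease to a limit $M(\infty)$.

**Lemma 6.** *Let $h\in C^2(\mathbb R)$ have compactly supported derivative, and let $\zeta\in C_c^\infty(\Omega_T)$ with $|\zeta|\le1$. Let $\psi\in\mathcal W$, $0\le\psi\le1$, have flux $\Sigma$ and source $\gamma$, with $|\Sigma||h'(y)Dy|\in L^1$. Then*
$$\Big|\int\zeta\psi h''(y)Y\cdot Dy+h'(y)Y\cdot D(\zeta\psi)+\Sigma\cdot\big(\zeta h'(y)Dy+h(y)D\zeta\big)-\psi h(y)\zeta_t\Big|$$
*is at most $\|h\|_\infty\|\gamma\|+\|h'\|_\infty\mathcal R$. One may take $\mathcal R=0$ if $y=w$. For any of the three pairs, one may take $\mathcal R=M(l)-M(\infty)$ if $\psi=0$ a.e. outside $O_l$.*

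*Proof.* Fix a level $m$ and put $K_m=\operatorname{supp}\zeta\setminus O_m$. We first show that

$$Y^\varepsilon\to Y\ \text{ in }L^{p'}(K_m),\qquad D(y^\varepsilon)\to Dy\ \text{ in }L^p(K_m).\tag{18}$$

Let $(x,t)\in K_m$ and let $\varepsilon$ be small. Since $\varepsilon^2\le m^{2-p}\varepsilon^p$, (16) gives $\langle Z(\cdot,t')\rangle_{B_\varepsilon(x)}\le C_0m$ for a.e. $t'$ with $|t'-t|<\varepsilon^2$. By Hölder's inequality and $(1+\alpha)(p-1)<1$,
$$|Y^\varepsilon(x,t)|^{p'}\le Cm\,\langle g_m\rangle_{B_\varepsilon(x)\times(t-\varepsilon^2,t+\varepsilon^2)}.$$
The right side converges in $L^1$, and $Y^\varepsilon\to Y$ in measure. This gives the first limit.

For the second, fix a smooth $\omega$ with $0\le\omega\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Take $L>\max\{C_0,L_0(C_0)\}$ and write $y=y_1+y_2$ with $y_1=y\,\omega(Z/(Lm))$. Then $Dy_1\in L^p$, and $Dy_1=Dy$ a.e. in $K_m$. Also $|y_2|\le2Z\mathbb 1_{\{Z>Lm\}}$. Differentiating the kernel and using Lemma 4 at level $m$, we get
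$$\int_{K_m}|D(y_2^\varepsilon)|^p\le C_m\varepsilon^{-p}\int\min\{1,e_\varepsilon^q\}\to0.$$
This proves (18).

Put $\psi_m=\psi(1-\chi_m)$. By (R2) its flux is $(1-\chi_m)\Sigma-\psi\Sigma_m$, and its source has mass at most $\|\gamma\|+o(1)$ as $m\to\infty$. The function $\psi_m$, its gradient and its flux vanish a.e. in $O_m$.

Multiply the equation for $y^\varepsilon$ by $\zeta\psi_mh'(y^\varepsilon)$. Integrate by parts, using the equation for $\psi_m$ in the time term, and let $\varepsilon\to0$ by (18). The datum contributes nothing if $y=w$. Otherwise it contributes at most
$$\|h'\|_\infty\lim_\varepsilon\int_{O_l\setminus O_m}|\mu|^\varepsilon\le\|h'\|_\infty(M(l)-M(\infty)).$$
This proves the inequality for $\psi_m$.

Now let $m\to\infty$. By (17), $\psi_m\to\psi$ and $D\psi_m\to D\psi$ in $L^p$, and the fluxes converge in $L^{p'}$. By (12), $h''(y)Y\cdot Dy\in L^1$ and $h'(y)Y\in L^{p'}$. The remaining error is
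$$\int|\Sigma_m||h'(y)Dy|\le\frac Cm\Big(\int_{\{Z\le m\}}G^p\Big)^{1/2}\Big(\int h'(y)^2\,Y\cdot Dy\Big)^{1/2}=O(m^{-1/2}).$$
The lemma follows. ∎

For $H\in C^2$ with $H''$ compactly supported, consider the distribution
$$\partial_tH(w)-\operatorname{div}(H'(w)F)+H''(w)F\cdot Dw.$$
It is linear in $H$ and vanishes for $H(s)=s$. By Lemma 6 with $\psi=1$, it also vanishes when $H'$ has compact support. So there is a distribution $\nu$, independent of $H$, with

$$\partial_tH(w)-\operatorname{div}(H'(w)F)+H''(w)F\cdot Dw=\Big(\int_{\mathbb R}H''\Big)\nu.\tag{19}$$

Take $H$ convex with $\int H''=1$ and $H=0$ on $(-\infty,s]$, and let $s\to\infty$. The first two terms tend to zero, so $\nu$ is a nonnegative measure. We must show that $\nu=0$.

### 4.4 Separating the two signs of $w$

**Lemma 7.** *Let $K\Subset\Omega_T$ and $0<\delta\le1$. For each of the three pairs,*

$$\limsup_{k\to\infty}\frac1k\int_{K\cap O_k\cap\{|y|<\delta k\}}Y\cdot Dy\le C\delta^p.\tag{20}$$

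*For $A>1$ and $U\in\{u,v\}$,*

$$\limsup_{k\to\infty}\frac1k\int_{K\cap\{k/A\le|U|\le Ak\}\cap\{|w|<\delta k\}}|Dw|^p\le C_A\delta^p.\tag{21}$$

*The constants do not depend on $\delta$.*

*Proof.* Let $\vartheta(s)=\min\{1,(2-|s|)^+\}$. Let $h$ be the compactly supported even function with
$$h''(s)=k^{-1}\vartheta(s/(\delta k))-\delta\vartheta(s).$$
For large $k$ we have $|h'(s)|\le C\delta\vartheta(s/(\delta k))$ and $|h|\le C\delta^2k$. Take $\zeta\in C_c^\infty(\Omega_T)$ with $\mathbb 1_K\le\zeta\le1$.

For (20) we use $\psi=\chi_k^2$. For (21) we use $y=w$ and $\psi=\eta(U/k)^2$, where $\eta\in C_c^\infty(\mathbb R\setminus\{0\})$, $0\le\eta\le1$, and $\eta(s)=1$ for $1/A\le|s|\le A$. In this second case constants may depend on $A$.

In both cases $\|\gamma\|\le C/k$ and $k|\Sigma|\le CG^{p-1}$. Also $\psi$ and $\Sigma$ vanish a.e. outside $O_{c'k}$ for some fixed $c'>0$. Put
$$\Theta=\zeta\,\vartheta(y/(\delta k)),\qquad\mathcal E=\frac1k\int\Theta\psi\,Y\cdot Dy.$$
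By (12), $\mathcal E\le C$. Lemma 6 gives

$$\mathcal E\le C\delta\int\Theta\big(|Y||D\psi|+|\Sigma||Dy|\big)+C\delta^2+o(1).\tag{22}$$

Here $o(1)$ collects $\mathcal R$, the integral of $\psi Y\cdot Dy$ over $\{|y|<2\}$, and the terms with derivatives of $\zeta$. The last of these are at most $C_\zeta\int_{O_{c'k}}(G^{p-1}+k)$, which tends to zero by Lemma 5.

In the first case, $|D\psi|\le2\psi^{1/p'}|D\chi_k|$ and $|\Sigma|\le2\psi^{1/2}|\Sigma_k|$. By (12), (17) and Hölder's inequality, (22) becomes
$$\mathcal E\le C\delta(\mathcal E^{1/p'}+\mathcal E^{1/2})+C\delta^2+o(1).$$
Young's inequality gives (20).

In the second case, (1) gives
$$|F||D\psi|+|\Sigma||Dw|\le\frac Ck\psi^{1/2}G_0^{p-1}|Dw|\le\frac Ck(\psi F\cdot Dw)^{1/2}G_0^{p/2}.$$
On the set where $\Theta\psi\ne0$ we have $|u|,|v|\le Ck$, so the integral of $G_0^p$ over this set is at most $Ck$. Thus $\mathcal E\le C\delta\mathcal E^{1/2}+C\delta^2+o(1)$, and $\limsup\mathcal E\le C\delta^2$. By (12) and Hölder's inequality, the expression under the limit in (21) is at most $C\mathcal E^{p/2}$. ∎

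**Lemma 8.** *Let $K\Subset\Omega_T$, $0<\delta\le1$, $L\ge1$ and $\epsilon>0$. There are functions $\varphi_k^\pm\in L^p(0,T;W^{1,p})$ such that*
$$\varphi_k^\pm=0\ \text{ on }\{\pm w\le0\},\qquad\varphi_k^\pm\ge1\ \text{ on }\{\pm w>\delta k,\ Z\le Lk\},$$
$$\limsup_{k\to\infty}k^{p-1}\int_{K\cap O_k}|D\varphi_k^\pm|^p\le\epsilon.$$

*Proof.* Let $\phi_J(s)$ equal $0$ for $s\le2^{-J-1}\delta$, equal $1$ for $s\ge\delta/2$, and be affine in $\log s$ in between. Then $\phi_J'(s)\le C/(Js)$ for $s>0$. For $A\ge L$ put
$$\eta(s)=\phi_J(|s|)\vartheta(s/A),\qquad\varphi_k^\pm=\phi_{J'}(\pm w/k)\big(\eta(u/k)+\eta(v/k)\big).$$
These are Lipschitz functions of truncations of $u$ and $v$. If $|w|>\delta k$, then one of $|u|,|v|$ exceeds $\delta k/2$. So the pointwise properties hold.

Let $U\in\{u,v\}$. Apply (20) with $y=U$ on each of the $J$ dyadic intervals where $\phi_J$ varies, and apply (12) on $\{Ak<|U|<2Ak\}$. This gives
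$$\limsup_kk^{p-1}\int_{K\cap O_k}|D(\eta(U/k))|^p\le CJ^{1-p}+CA^{1-p}.$$
In the same way, (21) gives
$$\limsup_kk^{p-1}\int_K\eta(U/k)^p\,|k^{-1}\phi_{J'}'(\pm w/k)Dw|^p\le C(\delta,J,A)\,(J')^{1-p}.$$
Choose $J$ and $A$ large, and then $J'$ large. ∎

### 4.5 The measure $\nu$ vanishes

Fix a convex $H_0\in C^2$ with $H_0=0$ on $(-\infty,1]$, $H_0(s)=(s-1)^{p'}$ for $s$ slightly larger than $1$, and $H_0'=1$ on $[2,\infty)$. For $0<\delta\le1/2$ put $\ell=\delta k$ and
$$H_\pm(s)=\ell H_0(\pm s/\ell),\qquad\lambda_\pm=H_\pm''(w)F\cdot Dw,\qquad b=\frac{|F|^{p'}}{(1+|w|/\ell)^{1/(p-1)}}.$$
We have $H_0'(s)^p\le CH_0(s)/(1+|s|)$. Using also (12) and $1/(p-1)>1$, we get

$$|H_\pm'(w)F|\le Cb^{1/p'}(H_\pm(w)/\ell)^{1/p},\qquad\int b\le C\ell.\tag{23}$$

**Step 1: a local estimate.** The point is that $H_+(w)$ and $H_-(w)$ have the same source $\nu$.

Let $Q=B\times I$ be a $k$-cylinder with $2Q=2B\times I^*\Subset\Omega_T$. Choose a cutoff $\theta$ with $\mathbb 1_B\le\theta\le\mathbb 1_{2B}$ and $|D\theta|\le Cr^{-1}\theta^{1/p}$. Put
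$$N_\pm(t)=\int\theta H_\pm(w)\,dx,\qquad N=\min\{N_+,N_-\}.$$
Let $\nu_\theta$ be the projection of $\theta\nu$ onto the time axis. By (19),
$$N_\pm'=\nu_\theta-d_\pm,\qquad d_\pm(t)=\int\big(H_\pm'(w)F\cdot D\theta+\theta\lambda_\pm\big)dx\in L^1(I^*).$$
So $N_+-N_-$ is absolutely continuous. Since $N=N_+-(N_+-N_-)^+$, we obtain
$$N'=\nu_\theta-d_+\mathbb 1_{\{N_+\le N_-\}}-d_-\mathbb 1_{\{N_+>N_-\}}.$$
Test with a cutoff in time equal to $1$ on $I$, and use (23):
$$\nu(Q)\le CP_Q+Ck^{\frac{2-p}p}\ell^{-\frac1p}\Big(\int_{2Q}b\Big)^{1/p'}P_Q^{1/p}+R_Q,$$
where
$$P_Q=\frac1\tau\int_{I^*}N\,dt,\qquad R_Q=\int_{2Q}\big(\lambda_+\mathbb 1_{\{N_+\le N_-\}}+\lambda_-\mathbb 1_{\{N_+>N_-\}}\big).$$
Now take a countable family of such cylinders whose doubles have bounded overlap, and put $P=\sum P_Q$. Hölder's inequality and (23) give

$$\nu\Big(\bigcup Q\Big)\le C_\delta(P+P^{1/p})+\sum R_Q,\tag{24}$$

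with $C_\delta$ independent of $k$. To estimate $P$ we use, for any $L\ge1$,

$$N(t)\le2Lk\min_\pm\big|\{\pm w>\delta k,\ Z\le Lk\}\cap2B\big|+2\int_{2B}Z\mathbb 1_{\{Z>Lk\}}\,dx.\tag{25}$$

At each time, one of the sets $\{\pm w\le0\}$ fills at least half of $2B$. We use that sign in (25).

Fix compact sets $K\subset\operatorname{int}K'$ and $K'\subset\Omega_T$.

**Step 2: outside $O_k$.** Fix $k$. Cover $K\setminus O_k$ by $k$-cylinders of a common small radius $r$, centred in this set, whose doubles have bounded overlap. By (16), Lemma 4 applies on each $2Q$.

Take $L=L_0(C_0)$. With the sign just chosen, apply Sobolev's inequality to $k^{-1}(\pm w)^+\omega(Z/(Lk))$. Together with (14) and (25), this gives
$$N(t)\le C_\delta kr^n\min\{1,e_{4r}(x,t)^q\}\qquad(x\in2B).$$
Hence $P\to0$ as $r\to0$, by (15).

Where $\lambda_+>0$ we have $H_+(w)>0=H_-(w)$. Almost every such $(x,t)$ is a spatial Lebesgue point of both functions. At such a point, once $r$ is small, $N_+(t)>N_-(t)$ for every $Q$ with $(x,t)\in2Q$. The symmetric statement holds for $\lambda_-$. By dominated convergence, $\sum R_Q\to0$. So (24) gives
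$$\nu(K\setminus O_k)=0.$$

**Step 3: inside $O_k$.** Take a Whitney covering of $O_k$ by $k$-cylinders, each with radius $1/20$ of the distance from its centre to the complement of $O_k$. Keep the cylinders that meet $K$. Their doubles lie in $O_k$ and have bounded overlap, while $21Q\not\subset O_k$.

For large $k$, Lemma 5 gives $84Q\subset K'$. By (16) applied to $21Q$, we have $\langle Z(\cdot,t)\rangle_{2B}\le C_1k$ for a.e. $t\in I^*$, with a fixed $C_1$.

Let $L\ge L_0(C_1)$, and take $\varphi_k^\pm$ from Lemma 8 for the set $K'$. Poincaré's inequality bounds the first term in (25) by
$$CLkr^p\sum_\pm\int_{2B}|D\varphi_k^\pm|^p\,dx.$$
Put $\iota=(\beta p^*-1)/q>0$. By (14) and $\min\{1,s\}\le s^{1/q}$, the second term is at most
$$CL^{-\iota}k^{2-p}r^p\int_{2B}g_k\,dx.$$
Divide by $\tau=k^{2-p}r^p$, integrate in time and sum over the cylinders:
$$P\le CLk^{p-1}\sum_\pm\int_{K'\cap O_k}|D\varphi_k^\pm|^p+CL^{-\iota}.$$
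Thus $\limsup_kP\le CL\epsilon+CL^{-\iota}$. The quantity $P$ depends on neither $\epsilon$ nor $L$. Letting $\epsilon\to0$ and then $L\to\infty$ shows that $P\to0$ as $k\to\infty$.

Finally, by (20),
$$\limsup_k\sum R_Q\le\limsup_k\frac C{\delta k}\int_{K'\cap O_k\cap\{|w|<2\delta k\}}F\cdot Dw\le C\delta^{p-1}.$$
Step 2 and (24) now give $\nu(K)\le C\delta^{p-1}$. Since $\delta$ and $K$ are arbitrary, $\nu=0$.

### 4.6 Conclusion

Let $H\in C^2$ be even and convex, with $H(0)=0$, $H>0$ elsewhere, $|H'|\le1$ and $H''$ compactly supported. Let $\zeta\in C_c^\infty(\Omega_T)$ with $0\le\zeta\le1$. For a smooth function $\phi$ put
$$\mathcal L(\phi)=\int-H(w)\phi_t+H'(w)F\cdot D\phi.$$
Since $\nu=0$, (19) gives $\mathcal L((T-t)\zeta)\le0$.

Test the equation for $u_j-v_j$ with $(T-t)(1-\zeta)H'(u_j-v_j)$. Discard the nonnegative term containing $H''$ and let $j\to\infty$:
$$\mathcal L((T-t)(1-\zeta))\le T\limsup_j\int(1-\zeta)\varrho_j.$$
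Adding the two inequalities gives
$$\int_{\Omega_T}H(w)\le T\limsup_j\int(1-\zeta)\varrho_j.$$
By (2), $w=0$. This proves Proposition 2 for (P), and hence Theorem A. ∎

## 5. The elliptic problem without homogeneity

Assume (ii) of Theorem B, and let $u,v$ be as in Proposition 2. Fix $T>1$. The function $u_j(x)\mathbb 1_{\{t>1\}}$ is an energy solution of (P), and $u_j\to u$ in $L^1$. Hence $u(x)\mathbb 1_{\{t>1\}}$ is the approximable solution of (P) with datum
$$\mu\otimes\mathbb 1_{\{t>1\}}dt+u\,dx\otimes\delta_{t=1}.$$
The same holds for $v$. By (3) in Theorem A,
$$(T-1)\int_{\{|w|<s\}}F\cdot Dw\,dx\le s\|w\|_{L^1(\Omega)}.$$
Letting $T\to\infty$ gives $Dw=0$ a.e. The last paragraph of Section 3 does not use homogeneity, and gives $w=0$. This completes the proof of Theorem B. ∎
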